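# Two-species annihilation in a driven lattice gas in two and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles of two species hop on $\mathbb Z^d$ with a common drift along a lattice axis. Like particles exclude each other and unlike particles annihilate. For equal initial densities, Ispolatov, Krapivsky, and Redner predicted in 1995 that the drift changes the decay exponent of the density only below two dimensions. We prove their exponents for every $d\ge2$. The density is $t^{-1/2}$ up to logarithmic factors in the marginal dimension $d=2$, asymptotic to an explicit multiple of $t^{-3/4}$ for $d=3$, and of exact order $t^{-1}$ for $d\ge4$. The proof combines a monotone coupling that commutes with the interchange of species, entropy production, and a bound on the spreading of a second class particle.

## 1 Annihilation, exclusion, and drift

In 1978 Ovchinnikov and Zeldovich [13], and later Toussaint and Wilczek [15], observed that the law of mass action fails for the reaction $A+B\to\emptyset$ in low dimensions. A volume of side $\sqrt t$ starts with a surplus of order $t^{d/4}$ of one species, and this surplus cannot react before time $t$. For independent random walks with equal initial densities, Bramson and Lebowitz [3] proved that the density satisfies
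$$
c\,t^{-\alpha}\le\rho(t)\le C\,t^{-\alpha},\qquad \alpha=\min(d/4,1). \tag{1.1}
$$
They also identified the Gaussian structure of the domains for $d<4$ [4]. Belitsky [1] obtained (1.1) for symmetric jumps with exclusion. Subsequent mathematical work has concentrated on unequal jump rates and on the case of one species at rest, see [2,5,10]. Here we consider exclusion together with a drift.

A configuration is $\eta\in\{-1,0,1\}^{\mathbb Z^d}$, where $1$ stands for $A$ and $-1$ for $B$. A particle of either species attempts a nearest neighbor step $z$ at rate $p(z)$. If the target is empty, the particle moves. If it holds a like particle, nothing happens. If it holds an unlike particle, both disappear. We assume
$$
\nu_i=p(e_i)+p(-e_i)>0\ \text{ for all } i,\qquad p(e_i)=p(-e_i)\ \text{ for } i\ge2. \tag{1.2}
$$
The drift $v=p(e_1)-p(-e_1)$ is arbitrary, and $p(-e_1)=0$ is allowed. Initially the sites are independent and take each of the values $\pm1$ with probability $\rho_0/2$, where $0<\rho_0\le1$. The quantity of interest is $\rho(t)=\mathbb E|\eta_t(0)|$.

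Without exclusion a common drift is removed by passing to a moving frame. It was therefore a surprise when Janowsky [9] found numerically that for $d=1$ the driven system decays as $t^{-1/3}$. Recent simulations show the same effect for other nonlinear hopping rules [14]. The explanation of Ispolatov, Krapivsky, and Redner [8] is that exclusion makes the current nonlinear. Formally the signed density $u$ satisfies
$$
\partial_tu+v\,\partial_1\big(u-u|u|\big)=\tfrac12\sum_i\nu_i\partial_i^2u. \tag{1.3}
$$
A domain then has width $\sqrt t$ and length $\max(\sqrt t,\rho t)$. Equating $\rho$ with the inverse square root of its volume, as long as this exceeds the mass action value $1/t$, leads to their prediction
$$
\rho(t)\approx t^{-(d+1)/6}\ \ (d\le2),\qquad t^{-d/4}\ \ (2\le d\le4),\qquad t^{-1}\ \ (d\ge4). \tag{1.4}
$$
For $d=2$ the nonlinear and diffusive terms in (1.3) have the same order at all times. We are not aware of a proof of (1.4) for any $d\ge2$ with $v\ne0$. The methods of [1,3] use that the mean of $\eta_t$ obeys a closed linear equation, a property which is lost here.

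Our main result is that, for all rates satisfying (1.2), all $\rho_0$, and all large $t$,
$$
t^{-1/2}(\log t)^{-C}\le\rho(t)\le t^{-1/2}(\log t)^{C}\qquad\text{for } d=2, \tag{1.5}
$$
$$
\rho(t)=(c_*+o(1))\,t^{-3/4}\qquad\text{for } d=3, \tag{1.6}
$$
$$
c\,t^{-1}\le\rho(t)\le C\,t^{-1}\qquad\text{for } d\ge4. \tag{1.7}
$$
Here $c_*=(2\rho_0/\pi)^{1/2}\prod_{i=1}^d(4\pi\nu_i)^{-1/4}$ is the Toussaint–Wilczek amplitude, which does not depend on $v$. These statements are the content of Theorems 4.2, 5.1, 6.1, and 7.1. Appendix B extends (1.5) to a drift in any direction. We do not decide whether the logarithms in (1.5) can be dropped, and for $d\ge3$ our argument needs the drift to be along an axis.

The starting point is a construction of the process that is both monotone and odd under the interchange of species. It bounds the fluctuations of the surplus without any reference to (1.3). To show that the minority species disappears locally we use entropy production, in the spirit of [7], since it is insensitive to the drift. Applied to the maximum of $\eta_t$ and a stationary exclusion process, it yields an iteration of De Giorgi type that controls regions of high density. This in turn bounds the effect of the nonlinear current on a second class particle and leads to the lower bounds. Tracking single discrepancies is a familiar tool for annihilating systems [5,10]. The Green function argument in Section 6 is related to the derivation of a rate equation by van den Berg and Kesten [16].

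Constants $c,C>0$ depend only on $d,p,\rho_0$. We write $f\preceq g$ if $f\le C(\log t)^Cg$ for all large $t$. The pairing $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|$ are those of $\ell^2$ with counting measure.

## 2 An odd monotone coupling, variance bounds

Arrows from $x$ to $y$ occur at the times of independent Poisson processes of rate $p(y-x)$. At such an arrow we update
$$
\eta(y)\to\operatorname{sgn}\big(\eta(x)+\eta(y)\big),\qquad \eta(x)\to w_{xy}(\eta)=\eta(x)+\eta(y)-\operatorname{sgn}\big(\eta(x)+\eta(y)\big), \tag{2.1}
$$
with $\operatorname{sgn}0=0$. Thus $w_{xy}=\pm1$ if both sites carry $\pm1$, and $w_{xy}=0$ otherwise. This is the dynamics of Section 1. All processes below use the same arrows.

Both new values in (2.1) are odd, nondecreasing functions of $\eta(x)+\eta(y)$, and this sum is conserved. Hence, for fixed arrows, the evolution preserves order, commutes with $\eta\mapsto-\eta$, and does not increase $\sum_x|\eta(x)-\eta'(x)|$. For a jointly translation invariant pair, $\mathbb E|\eta_t(0)-\eta'_t(0)|$ is nonincreasing. A configuration with values in $\{0,1\}$ evolves as the exclusion process, for which every Bernoulli measure is stationary.

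Let $\eta^{x,j}_t$ be the process with the initial value at $x$ replaced by $j$. Then $\eta^{0,1}_t-\eta^{0,0}_t$ is the indicator of a single site $X_t$, the second class particle. We call $X_t$ *blocked* at the bond $b$ if $w_b(\eta_t^{0,1})-w_b(\eta_t^{0,0})=1$, which requires $X_t\in b$.

An arrow along a bond containing $X_t$ puts $X_t$ at its tail if $X_t$ is blocked there, and at its head otherwise. So $X_t$ makes the step $z$ at rate $p(-z)$ in the first case and at rate $p(z)$ in the second. By sign symmetry, $\mathbb Ew_b(\eta^{0,0}_t)=0$ and $\mathbb Ew_b(\eta_t^{0,-1})=-\mathbb Ew_b(\eta_t^{0,1})$. Therefore
$$
\mathbb E\big[w_b(\eta_t)\,\eta_0(0)\big]=\rho_0\,\mathbb P(X_t\text{ is blocked at }b). \tag{2.2}
$$

**Proposition 2.1.** *For summable $\phi,\psi$ and $t\ge0$,*
$$
\mathbb E\big(\langle\phi,\eta_t\rangle-\langle\psi,\eta_0\rangle\big)^2\le\rho_0\,\mathbb E\|\phi(\cdot+X_t)-\psi\|^2, \tag{2.3}
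$$
$$
\operatorname{Var}\langle\phi,|\eta_t|\rangle\le C\Big(1+\int_0^t\rho(s)\,ds\Big)\|\phi\|^2. \tag{2.4}
$$

**Proof.** It suffices to treat finitely supported $\phi,\psi$. Set $F=\langle\phi,\eta_t\rangle-\langle\psi,\eta_0\rangle$ and condition on the arrows and on $|\eta_0|$. Then $F$ is an odd function of finitely many independent signs, so its conditional mean vanishes. The Efron–Stein inequality in these signs gives
$$
\mathbb EF^2\le\rho_0\sum_x\mathbb E\big(\tfrac12(F^{x,1}-F^{x,-1})\big)^2 ,
$$
where $F^{x,j}$ is computed from $\eta^{x,j}$. Each of $F^{x,1}-F^{x,0}$ and $F^{x,0}-F^{x,-1}$ has the law of $\phi(x+X_t)-\psi(x)$. Convexity proves (2.3).

For (2.4) we also use the Poincaré inequality for Poisson processes [11]. It bounds the variance by the mean square change caused by inserting one point, integrated against the intensity. Resampling the initial value at $x$, or inserting an arrow out of $x$, changes $|\eta_t|$ by a function $\Delta_x$ with $\|\Delta_x\|_1\le2$. By Cauchy–Schwarz and translation invariance,
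$$
\sum_x\mathbb E\langle\phi,\Delta_x\rangle^2\le2\sum_x\mathbb E\langle\phi^2,|\Delta_x|\rangle=2\|\phi\|^2\,\mathbb E\|\Delta_0\|_1 .
$$
An arrow out of an empty site has no effect. Hence $\mathbb E\|\Delta_0\|_1\le2\rho(s)$ for an arrow inserted at time $s$. $\square$

## 3 Entropy production and local equilibrium

In Sections 3 and 4 we work on the torus of side $N$, where Proposition 2.1 holds unchanged. Constants do not depend on $N$. We let $N\to\infty$ at fixed time, and local expectations then converge to those on $\mathbb Z^d$, uniformly on bounded time intervals. The sides of the torus and of all cubes are powers of $2$, at least $2$.

Let $\sigma$ be a random configuration with translation invariant law $\mu$, and set $f=\sqrt\mu$. Write $f^{xy}$ for $f$ composed with the exchange of the sites $x,y$, and $\nabla_bf=f^{xy}-f$ for a nearest neighbor bond $b=\{x,y\}$. The Dirichlet form per site is
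$$
D(\sigma)=N^{-d}\sum_b\|\nabla_bf\|^2 .
$$
Let $R(t)=-\dot\rho(t)/2$ be the rate of annihilations per site and put $\mathcal D(t)=D(\eta_t)+R(t)$. Since $\nu_i>0$, a given bond carries an unlike pair with probability at most $CR(t)$.

**Lemma 3.1.** *Let $T\ge1$ and $\Lambda_T(x)=x\log(eT/x)$. Let $\zeta_s$ be Bernoulli, coupled to $\eta_s$ in a translation invariant way, and set $\delta=\mathbb P(\eta_s(0)>\zeta_s(0))$. Then, with $\xi_t=\max(\eta_t,\zeta_t)$,*
$$
\int_s^{s+T}\mathcal D(t)\,dt\le C\Lambda_T(\rho(s)),\qquad\int_s^{s+T}D(\xi_t)\,dt\le C\Lambda_T(\delta). \tag{3.1}
$$

**Proof.** *(i) exceptional arrows.* Let $\sigma_t$ be either $\eta_t$ or $\xi_t$. The *exclusion rule* moves the content of the tail of an arrow to its head if the head is empty, and otherwise does nothing. Call an arrow exceptional if it acts on $\sigma_t$ in a different way, and let $r(t)$ be the mean rate of such arrows per site.

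For $\eta_t$ the exceptional arrows are the annihilations. For $\xi_t$, monotonicity shows that the new configuration lies below the one given by the exclusion rule. Thus each exceptional arrow lowers $\sum_x(\xi(x)-\zeta(x))$, while the other arrows preserve it. Hence $\int_s^\infty r\le x_0$, where $x_0=\rho(s)$ in the first case and $x_0=\delta$ in the second.

*(ii) entropy production.* Let $\mu$ be the law of $\sigma_t$ and $S=-N^{-d}\sum\mu\log\mu$. For $t>s$ the support of $\mu$ is constant, so $S$ is differentiable. Let $\lambda(\sigma,\sigma')$ be the rates of the exclusion rule. They are doubly stochastic, since for an occupied set $O$ the total entrance and exit rates both equal $|O|\sum_zp(z)-\sum_{x,y\in O}p(y-x)$.

Abbreviate $\mu=\mu(\sigma)$ and $\mu'=\mu(\sigma')$. The probability flux from $\sigma$ to $\sigma'$ has the form $\mu(\lambda-\lambda_1)+\mu\lambda_2$. Here $0\le\lambda_1\le\lambda$ accounts for the exclusion moves replaced by exceptional ones, and $\lambda_2$ for the exceptional moves. They satisfy
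$$
\sum\mu\lambda_1\le N^dr,\qquad\sum\mu\lambda_2=N^dr,\qquad\sum\mu'\lambda_2\le CN^d .
$$
For the first part of the flux we use $\mu\log(\mu/\mu')\ge2\mu-2\sqrt{\mu\mu'}$ and double stochasticity. For the second we use the log-sum inequality. This gives
$$
\dot S\ge N^{-d}\sum\lambda\,\big(\sqrt\mu-\sqrt{\mu'}\big)^2-2r-r\log(C/r).
$$
The sum controls all terms of $D(\sigma_t)$ except the exchanges of unlike particles, and those contribute at most $Cr$. Enlarging $C$, we obtain
$$
D(\sigma_t)+r\le C\big(\dot S+r\log(C/r)\big). \tag{3.2}
$$

*(iii) integration.* By Jensen's inequality, $\int_s^{s+T}r\log(C/r)\le C\Lambda_T(x_0)$. For $\eta_t$ one has $0\le S\le\rho(s)\log(2e/\rho(s))$. The entropies of $\xi_t$ and $\zeta_t$ differ by at most that of $\xi_t-\zeta_t$, which is at most $\delta\log(e/\delta)$ per site. The entropy of $\zeta_t$ is constant in time. In both cases, therefore, $S(s+T)-S(s)\le C\Lambda_T(x_0)$. $\square$

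For a translation invariant $\xi$ with values in $\{0,1\}$, define its *excess over density $k$* by
$$
\delta_k(\xi)=\min\mathbb P\big(\xi(0)>\zeta(0)\big).
$$
The minimum is over translation invariant couplings with a Bernoulli field $\zeta$ of density $k$. We set $\delta_k=0$ for $k\ge1$. The excess is nonincreasing in $k$ and monotone in $\xi$.

Let $\bar\xi_\ell$ be the density of $\xi$ in a cube of side $\ell$. Divide this cube into subcubes of side $m\le\ell$. We call the cube *uneven* if at least a quarter of the subcubes have density below $\bar\xi_\ell/2$.

**Lemma 3.2.** *With $\varepsilon_\ell(\xi)=(\ell^2D(\xi)+\ell^{-d})\log\ell$,*
$$
\delta_k(\xi)\le C\varepsilon_\ell(\xi)+\mathbb E(2\bar\xi_\ell-k)^+, \tag{3.3}
$$
$$
\mathbb E\big[\bar\xi_\ell;\ \bar\xi_\ell\ge64m^{-d},\text{ uneven}\big]\le C\varepsilon_\ell(\xi). \tag{3.4}
$$

**Proof.** Partition the torus into cubes of side $\ell$ and condition on their particle numbers $\mathbf n$. Let $\mu_{\mathbf n}$ be the conditional law and $U_{\mathbf n}$ the uniform law given $\mathbf n$. Let $P_{\mathbf n}$ be the product measure whose density $\theta_x$ at $x$ equals the density of the cube containing $x$.

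The logarithmic Sobolev inequality (A.2), tensorized over the cubes, bounds the mean relative entropy $\mathbb EH(\mu_{\mathbf n}|U_{\mathbf n})$ by $CN^d\ell^2\log\ell\,D(\xi)$. A binomial law with integer mean has its mode at the mean, so $U_{\mathbf n}/P_{\mathbf n}\le(\ell^d+1)^{(N/\ell)^d}$. Thus
$$
\mathbb EH(\mu_{\mathbf n}|P_{\mathbf n})\le CN^d\varepsilon_\ell(\xi). \tag{3.5}
$$

Enumerate the sites, and let $q_x$ be the probability under $\mu_{\mathbf n}$ that $x$ is occupied, given the earlier sites. The relative entropy of Bernoulli($q$) with respect to Bernoulli($\theta$) is nonnegative and at least $q-\log(1+(e-1)\theta)$, hence at least $(q-2\theta)^+$. By the chain rule, (3.5) bounds $\sum_x\mathbb E(q_x-2\theta_x)^+$.

Now sample $\xi(x)=1\{V_x\le q_x\}$ and $\zeta(x)=1\{V_x\le k\}$, with independent uniform variables $V_x$ that are independent of $\mathbf n$. Then
$$
\mathbb P(\xi(x)>\zeta(x))=\mathbb E(q_x-k)^+\le\mathbb E(q_x-2\theta_x)^++\mathbb E(2\theta_x-k)^+ .
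$$
Averaging this coupling over translations proves (3.3).

Consider next a cube of density $\theta\ge64m^{-d}$. Under $P_{\mathbf n}$ its subcubes are independent, and each has density below $\theta/2$ with probability at most $e^{-\theta m^d/8}$. So the cube is uneven with probability at most
$$
2^{(\ell/m)^d}e^{-\theta\ell^d/32}\le e^{-\theta\ell^d/64}.
$$
Let $F$ be the sum of $\theta\ell^d/64$ over all uneven cubes with $\theta\ge64m^{-d}$. Then $P_{\mathbf n}(e^F)\le2^{(N/\ell)^d}$. The entropy inequality and (3.5) give (3.4). $\square$

From now on $a_m,b_m$ denote the densities of $A$ and $B$ in a cube of side $m$, and $\rho_2(t)=\max_i\mathbb P(\eta_t(0)\eta_t(e_i)\neq0)$. The next lemma is proved in Appendix A.

**Lemma 3.3.** *At any time,*
$$
\mathbb E[a_m;\ b_m>0]\le C\,m^d\log m\;\mathcal D, \tag{3.6}
$$
$$
\rho_2\le C\,\mathbb E(a_m+b_m)^2+Cm^2\mathcal D. \tag{3.7}
$$

## 4 From Bernoulli majorants to the decay of the density

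Set $\delta_k(t)=\delta_k(\eta_t^+)$. By step (i) of Lemma 3.1 this is nonincreasing in $t$. Moreover $\delta_k(t)\le\rho(t)/2\le k+\delta_k(t)$. The central estimate says that the excess contracts if one waits and raises the level.

**Lemma 4.1.** *Let $t$ be large, $T=t/\log^2t$, $t/2\le s\le t$, and $k>0$. Then*
$$
\delta_{36k}(s+T)\le\frac{\delta_k(s)}{72}+\frac{(\log t)^C}{k}\Big(t^{-d/2}+\frac{\rho(t/2)}t\Big). \tag{4.1}
$$

**Proof.** *(i) choice of scales.* Choose $\ell$ with $\ell\le\sqrt t/\log^3t<2\ell$, and let $m$ be minimal with $km^d\ge\log^2t$. We may assume $k<1/36$. We may also assume $m\le\ell$, since otherwise the right side of (4.1) exceeds $1$ for a suitable $C$.

Let $\zeta_s$ realize $\delta_k(s)$ and put $\xi=\max(\eta,\zeta)$. Note that $\Lambda_T(x)\le C(x+t^{-d})\log t$ for $x\le1$. By Lemma 3.1 there is a time $s'\in[s,s+T]$ at which both
$$
\varepsilon:=\varepsilon_\ell(\xi_{s'})\le\frac{C\delta_k(s)}{\log^2t}+C\ell^{-d}\log t,\qquad\mathcal D(s')\preceq\frac{\rho(t/2)+t^{-d}}t . \tag{4.2}
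$$
We work at this time in one cube of side $\ell$, and write $a=a_\ell$, $b=b_\ell$. Let $G$ be the event that $\zeta$ has density at most $2k$ in every subcube of side $m$. Then $\mathbb P(G^c)\le\ell^de^{-(\log t)^2/3}\le\varepsilon$.

*(ii) an abundant species is spread out.* Say that $A$ is *spread* if more than three quarters of the subcubes have $A$-density at least $a/4$. Suppose that $G$ holds, that $a\ge8k$, and that the cube is not uneven for $\xi$. Since $\bar\xi_\ell\ge a$, more than three quarters of the subcubes have $A$-density at least $a/2-2k\ge a/4$. So $A$ is spread. As $8k\ge64m^{-d}$, (3.4) yields
$$
\mathbb E[a;\ a\ge8k,\ A\text{ not spread}]\le C\varepsilon. \tag{4.3}
$$
The left side depends only on the law of $\eta_{s'}$. By sign symmetry the same bound holds for $B$.

*(iii) cubes with $a\ge16k$.* If $b\le a/2$, then $a\le(a-b)^2/(4k)$, and $\mathbb E(a-b)^2\le\ell^{-d}$ by (2.3) with $\psi=0$.

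If $b>a/2$, both densities are at least $8k$. When one species is not spread, we apply (4.3), using $a\le2b$ for $B$. When both are spread, at least half of the subcubes contain a $B$ and have $A$-density at least $a/4$. Then $a$ is at most $8$ times the average of $a_m1\{b_m>0\}$ over the subcubes, and (3.6) applies. Altogether
$$
\mathbb E[a;\ a\ge16k]\le C\big(\varepsilon+k^{-1}\ell^{-d}+m^d\log t\;\mathcal D(s')\big).
$$

*(iv) a new majorant.* On $G$ one has $\bar\xi_\ell\le a+2k$, so that $(2\bar\xi_\ell-36k)^+\le2a\,1\{a\ge16k\}$. By (3.3),
$$
\delta_{36k}(s+T)\le\delta_{36k}(\xi_{s'})\le C\varepsilon+2\,\mathbb E[a;\ a\ge16k].
$$
Inserting (4.2) and $m^d\le Ck^{-1}\log^2t$ completes the proof. $\square$

**Theorem 4.2.** *On $\mathbb Z^d$, $d\ge2$, one has $\rho(t)\preceq t^{-\alpha}$.*

**Proof.** We use $\rho(t)\le72k+2\delta_{36k}(t/2+T)$, together with (4.1) for $s=t/2$ and $k^2=t^{-d/2}+\rho(t/2)/t$. This gives
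$$
\rho(t)\le\tfrac1{72}\rho(t/2)+(\log t)^C\Big(t^{-d/4}+\sqrt{\rho(t/2)/t}\Big)\le\tfrac14\rho(t/2)+t^{-\alpha}(\log t)^{C'}.
$$
Let $N\to\infty$ and iterate, noting that $2^\alpha/4\le1/2$. $\square$

Iterating over the level instead of the time gives second moments. We allow a general decay exponent, as this will be needed in Section 7.

**Proposition 4.3.** *Suppose that $\rho(t)\preceq t^{-\beta}$ on $\mathbb Z^d$, with $0<\beta\le d/4$. Set $\vartheta^2=t^{-2\beta}+t^{-1-\beta}$. Then, uniformly in $m$ and in times $s\in[3t/4,t]$,*
$$
\mathbb E(a_m+b_m)^2\preceq\vartheta^2+m^{-2d}. \tag{4.4}
$$
*If $\beta=d/4$, then also*
$$
\int_{3t/4}^t\rho_2(s)\,ds\preceq t^{(2-d)/4}. \tag{4.5}
$$

**Proof.** Take $N$ so large that the assumed bound on $\rho(t/2)$ holds on the torus. Put $k_j=36^j\vartheta$ and $y_j=k_j\,\delta_{k_j}(t/2+jT)$. Then $y_0\preceq\vartheta^2$, and (4.1) gives
$$
y_{j+1}\le y_j/2+\vartheta^2(\log t)^C .
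$$
After $O(\log t)$ steps $k_j\ge1$, while the time is still below $3t/4$. By monotonicity, $\delta_k(s)\preceq\vartheta^2/k$ for $k\ge\vartheta$. For $k<\vartheta$ we use $\delta_k\le\rho$. Hence $\int_0^1\delta_k(s)\,dk\preceq\vartheta^2$.

A binomial variable $Z$ with mean $km^d$ satisfies $\mathbb E(Z-2km^d)^+\le\mathbb Ee^{Z-2km^d}\le e^{-(3-e)km^d}$. Therefore
$$
\mathbb Ea_m^2=4\int_0^{1/2}\mathbb E(a_m-2k)^+dk\le4\int_0^{1/2}\Big(\delta_k(s)+m^{-d}e^{-(3-e)km^d}\Big)dk .
$$
With sign symmetry this proves (4.4).

For (4.5) use (3.7) with $m$ of order $t^{1/4}$, together with (3.1) and (4.4). The integral is then $\preceq t^{1-d/2}+t^{-d/4}+t^{1/2-d/4}$, and the last term dominates. $\square$

## 5 The second class particle, lower bounds

We return to $\mathbb Z^d$. The density could decay faster than $t^{-d/4}$ if the nonlinear current dispersed the initial surplus over more than a diffusive volume. By (2.3) this is a question about $X_t$.

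**Theorem 5.1.** *Suppose that $\rho(t)\preceq t^{-d/4}$, as holds for $2\le d\le4$ by Theorem 4.2. Then there is $C_1$ such that*
$$
\lim_{t\to\infty}\mathbb P\big(|X_t-vte_1|>\sqrt t\,(\log t)^{C_1}\big)=0, \tag{5.1}
$$
*and $t^{-d/4}\preceq\rho(t)$.*

**Proof.** *(i) the lag.* Let $n_s\in\{0,1,2\}$ be the number of bonds parallel to $e_1$ at which $X_s$ is blocked, and set $Y_t=\int_0^tn_s\,ds$. Each such bond changes the drift by $-ve_1$. By (1.2), blocking does not affect the other rates. Hence
$$
X_t=v(t-Y_t)e_1+M_t ,
$$
where $M$ is a martingale with bounded jumps and bounded jump rates. In particular $\mathbb P(|M_s|>\sqrt s\log t)\le Ce^{-c\log^2t}$ for $\sqrt t\le s\le t$.

Fix $K\in[\sqrt t\log t,\,t]$. If $Y_s<K$ and $|M_s|\le\sqrt s\log t$, then any blocking bond $\{y,y+e_1\}$ has $y$ in a deterministic set $\Gamma_s$ with
$$
|\Gamma_s|\le CK(\sqrt s\log t)^{d-1}.
$$
By (2.2) and translation invariance, the expected number of blocking bonds with $y\in\Gamma_s$ equals
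$$
\rho_0^{-1}\,\mathbb E\Big[w_{0e_1}(\eta_s)\sum_{y\in\Gamma_s}\eta_0(-y)\Big].
$$
We bound this as in the level-one inequality for Boolean functions. The sum exceeds $|\Gamma_s|^{1/2}\log t$ in modulus with probability at most $2e^{-(\log t)^2/2}$, and $\mathbb E|w_{0e_1}(\eta_s)|\le\rho_2(s)$. Thus
$$
\mathbb E[n_s;\ Y_s<K]\preceq K^{1/2}s^{(d-1)/4}\rho_2(s)+t^{-1}.
$$
Cover $[\sqrt t,t]$ by intervals $[3u/4,u]$ in geometric progression and apply (4.5) to each. Since $Y_{\sqrt t}\le2\sqrt t$,
$$
\mathbb E\min(Y_t,K)=\int_0^t\mathbb E[n_s;\ Y_s<K]\,ds\preceq\sqrt t+K^{1/2}t^{1/4},
$$
uniformly in $K$. For $K$ equal to $\sqrt t$ times a sufficiently high power of $\log t$, Markov's inequality gives $\mathbb P(Y_t\ge K)\to0$. This proves (5.1).

*(ii) the surplus survives.* Let $\psi$ be the indicator of a cube whose side $L$ is of order $\sqrt t(\log t)^{C_1+1}$. Let $\phi$ be its translate by $\lfloor vt\rfloor e_1$. By (2.3) and (5.1),
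$$
\mathbb E\big(\langle\phi,\eta_t\rangle-\langle\psi,\eta_0\rangle\big)^2=o(L^d).
$$
On the other hand $\mathbb E|\langle\psi,\eta_0\rangle|\ge cL^{d/2}$. Hence $L^d\rho(t)\ge\mathbb E|\langle\phi,\eta_t\rangle|\ge c'L^{d/2}$. $\square$

Theorems 4.2 and 5.1 establish (1.5).

## 6 Sharp asymptotics in three and more dimensions

For $d\ge3$ the preceding bounds leave enough room to treat the nonlinear current as a perturbation. To exploit this we delete a few particles, so that the remaining ones of both species lie below a single stationary exclusion process.

Let $\gamma_k(t)=\delta_k(|\eta_t|)$. Given an optimal $\zeta_{t_0}$, start the *truncated process* from $\tilde\eta_{t_0}=\eta_{t_0}\zeta_{t_0}$. The inequalities $-\zeta\le\tilde\eta\le\zeta$ are preserved. So for $s\ge t_0$,
$$
|\tilde\eta_s|\le\zeta_s,\qquad\mathbb E|\eta_s(0)-\tilde\eta_s(0)|\le\gamma_k(t_0). \tag{6.1}
$$
In particular $\gamma_k$ is nonincreasing, and $j$ given distinct sites are all occupied in $\tilde\eta_s$ with probability at most $k^j$.

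Hellinger distances contract under maps, so $D(|\eta|)\le D(\eta)$. Averaging (3.3) over time and using (3.1) therefore gives
$$
\gamma_k(s+T)\le C\Big(\frac{\ell^2}T\Lambda_T(\rho(s))+\ell^{-d}\Big)\log\ell+\sup_{[s,s+T]}\mathbb E\big(2(a_\ell+b_\ell)-k\big)^+. \tag{6.2}
$$
This passes from the torus to $\mathbb Z^d$ by taking a weak limit of optimal couplings.

**Theorem 6.1.** *For $d=3$, $\lim_{t\to\infty}t^{3/4}\rho(t)=c_*$. For $d=4$, $\liminf_{t\to\infty}t\rho(t)\ge c_*$. For all $d\ge4$, $\rho(t)\le C/t$.*

**Proof.** *(i) truncation.* Here $3/4\le\alpha\le1$. Set
$$
t_0=t^{0.995},\qquad k=t_0^{-\alpha+0.01},\qquad\tau=t^{2/3}.
$$
Apply (6.2) on $[3t_0/4,t_0]$ with $\ell$ of order $t_0^{0.495}$. For its last term use $(2x-k)^+\le x^2/k$ and (4.4) with $\beta=\alpha$. We find $\gamma_k(t_0)\preceq t_0^{-\alpha-0.01}$. Since $k\le t^{-\alpha+0.015}$,
$$
\gamma_k(t_0)+k^2\sqrt t=o(t^{-\alpha}),\qquad k\tau^{-d/2}+k^3\tau=o(t^{-2\alpha}). \tag{6.3}
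$$
The error terms below are uniform in $s\in[t,2t]$.

*(ii) the signed density.* Let $\mathcal L$ be the generator of the free walk with rates $p$. Let $g_r(x)$ be the probability that this walk, started at $x$, is at $0$ at time $r$. We need the standard estimates
$$
\|\nabla g_r\|_1\le Cr^{-1/2},\qquad\|\nabla g_r\|\le Cr^{-1/2}\|g_r\|,\qquad\|g_r\|_\infty\le Cr^{-d/2},
$$
and $\|g_r\|^2\sim\prod_i(4\pi\nu_ir)^{-1/2}$ as $r\to\infty$.

An arrow from $x$ to $y$ transports the amount $\eta(x)-w_{xy}$. Hence the drift of $\langle\phi,\eta\rangle$ is
$$
\langle\mathcal L\phi,\eta\rangle-v\sum_x\big(\phi(x+e_1)-\phi(x)\big)\,w_{x,x+e_1}(\eta).
$$
Apply this to $\langle g_{\tau+s-r},\tilde\eta_r\rangle$ for $t_0\le r\le s$. The linear terms cancel. The terms with $w$ contribute at most $Ck^2\sqrt t$ in $L^1$. The martingale has variance at most
$$
k\int_\tau^\infty\sum_{x,z}p(z)\big(g_r(x+z)-g_r(x)\big)^2dr=k\|g_\tau\|^2\le Ck\tau^{-d/2}.
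$$
With $\phi=g_{\tau+s-t_0}$, it follows from (6.1) and (6.3) that
$$
\mathbb E\big|\langle g_\tau,\tilde\eta_s\rangle-\langle\phi,\eta_{t_0}\rangle\big|=o(t^{-\alpha}).
$$

For $d=3,4$, (5.1) shows that $X_{t_0}-vt_0e_1=o(\sqrt t)$ in probability. By (2.3), $\langle\phi,\eta_{t_0}\rangle$ then differs from $\langle\phi(\cdot+\lfloor vt_0\rfloor e_1),\eta_0\rangle$ by $o(\|\phi\|)$ in $L^2$. The latter is a sum of independent variables with total variance $\rho_0\|\phi\|^2$, and $\|\phi\|_\infty=o(\|\phi\|)$. The central limit theorem gives
$$
\mathbb E|\langle g_\tau,\tilde\eta_s\rangle|=c_*s^{-d/4}+o(t^{-\alpha}). \tag{6.4}
$$
For $d\ge5$, (6.4) holds as well, because both sides are $o(t^{-1})$ by (2.3) with $\psi=0$. The left side of (6.4) is at most $\rho(s)+\gamma_k(t_0)$. This proves the asserted lower bounds.

*(iii) the overlap of the species.* Let $h_s(z)=\mathbb P(\tilde\eta_s(0)=1,\ \tilde\eta_s(z)=-1)$, so that $h_s(0)=0$. Let $\bar{\mathcal L}$ be the generator of the difference of two independent free walks.

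Unless an arrow involves a third particle, an unlike pair moves freely and disappears on meeting. Hence $\partial_sh_s(z)=\bar{\mathcal L}h_s(z)+O(k^3)$, uniformly in $z\ne0$. At $z=0$, $\bar{\mathcal L}h_s(0)$ is the annihilation rate $\tilde R(s)$ of the truncated process. So on all of $\mathbb Z^d$,
$$
\partial_sh_s=\bar{\mathcal L}h_s-\tilde R(s)\,1_{\{0\}}+O(k^3).
$$
Put $a=\langle g_\tau,\tilde\eta_s^+\rangle$ and $b=\langle g_\tau,\tilde\eta_s^-\rangle$. Then $\mathbb E[ab]=(e^{\tau\bar{\mathcal L}}h_s)(0)$. Since $h_{s+\tau}(0)=0$, Duhamel's formula gives
$$
\mathbb E[ab]=\int_0^\tau e^{(\tau-r)\bar{\mathcal L}}(0,0)\,\tilde R(s+r)\,dr+O(k^3\tau).
$$
The difference walk is transient, and $\int_t^\infty\tilde R\le\rho(t)+\gamma_k(t_0)$. For fixed $\theta\in(0,1]$ there is therefore a time $s\in[t,(1+\theta)t]$ with
$$
\mathbb E[ab]\le C\rho(t)/(\theta t)+o(t^{-2\alpha}).
$$
The density of $\tilde\eta_s$ is $\mathbb E(a+b)$, and $a+b\le|a-b|+2\sqrt{ab}$. With (6.4) we conclude that
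$$
\rho((1+\theta)t)\le c_*t^{-d/4}+C\sqrt{\rho(t)/(\theta t)}+o(t^{-\alpha}).
$$

For $d=3$ the middle term is $\preceq t^{-7/8}$ by Theorem 4.2. Letting $t\to\infty$ and then $\theta\to0$ gives $\limsup t^{3/4}\rho(t)\le c_*$. For $d\ge4$ take $\theta=1$. Then $y(t)=t\rho(t)$ satisfies $y(2t)\le C+C\sqrt{y(t)}$ for large $t$, and is therefore bounded. $\square$

## 7 The lower bound above four dimensions

For $d\ge5$ the surplus is negligible compared with $1/t$, and one has to bound the annihilation rate instead. The truncated process annihilates at rate at most $Ck^2$. The difficulty is that (6.2) allows $k$ of order $\rho$ only if the decay is already known to be slow. Theorem 5.1 supplies the start of an induction.

**Theorem 7.1.** *For $d\ge5$ and large $t$, $\rho(t)\ge c/t$.*

**Proof.** The density is continuous, tends to $0$, and stays positive because $\dot\rho\ge-C\rho$. For large $n$ let $t_n$ be the first time at which $\rho=2^{-n}$, and set $T_n=t_{n+1}-t_n$. By Theorem 6.1, $t_{n+1}\le C2^n$ and $\int_0^{t_{n+1}}\rho\le Cn$. Since $d\ge5$, we can fix $\kappa$ with
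$$
3/(d-1)<\kappa<4/d .
$$

*(i) start.* One has $T_n\ge2^{\kappa n}$ for infinitely many $n$. Otherwise $\rho(t)\le Ct^{-1/\kappa}$ with $1/\kappa>d/4$. The hypothesis of Theorem 5.1 would then hold and its conclusion would fail.

*(ii) induction.* Let $n$ be large with $T_n\ge2^{\kappa n}$. Apply (6.2) with $s=t_n$, $T=T_n$, $\ell$ of order $\sqrt{T_n}/n^2$, and
$$
k=\max\big(2^{2-n},\ n^{2d+2}\,2^n\,T_n^{-d/2}\big).
$$
Here $k\le1$ because $\kappa d/2>1$. On $[t_n,t_{n+1}]$ the variable $Z=a_\ell+b_\ell$ has mean at most $k/4$. By (2.4),
$$
\mathbb E(2Z-k)^+\le2\operatorname{Var}(Z)/k\le Cn\ell^{-d}/k .
$$
Thus (6.2) gives $\gamma_k(t_{n+1})\le C2^{-n}/n$.

Truncate at time $t_{n+1}$. By (6.1),
$$
2^{-n-2}=\rho(t_{n+1})-\rho(t_{n+2})\le2\gamma_k(t_{n+1})+Ck^2T_{n+1}.
$$
Using $(d-1)\kappa>3$, we obtain for large $n$
$$
T_{n+1}\ge c\min\big(2^n,\ n^{-4d-4}\,2^{-3n}\,T_n^d\big)\ge\min\big(c2^n,\ 4T_n\big).
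$$
In particular $T_{n+1}\ge2^{\kappa(n+1)}$, so the step can be repeated. The ratio $T_n/2^n$ at least doubles until it reaches $c/2$, and afterwards it does not fall below this value. Hence $t_n\ge c'2^n$ for all large $n$, which is the claim. $\square$

## A Appendix: Exchanging distant sites

Let $\Gamma$ be a self-avoiding path from $x$ to $y$. The exchange of $x$ and $y$ is a product of nearest neighbor exchanges, going along $\Gamma$ and back, in which each bond is used at most twice. During this sequence the content of any site other than $x,y$ is displaced by at most one step. By the triangle inequality,
$$
\|f^{xy}-f\|\le2\sum_{b\in\Gamma}\|\nabla_bf\|. \tag{A.1}
$$

*Logarithmic Sobolev inequality.* Let $U$ be the uniform measure on configurations in $\{0,1\}^n$ with a given number of particles. Lee and Yau [12] proved that, with a universal constant,
$$
H(\mu|U)\le C\,\frac{\log n}n\sum_{x,y}\|f^{xy}-f\|^2,\qquad f=\sqrt\mu .
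$$
In a cube of side $\ell$, join $x$ to $y$ by adjusting one coordinate after the other. These paths have length at most $d\ell$, and each bond lies on at most $C\ell^{d+1}$ of them. By (A.1) and Cauchy–Schwarz,
$$
H(\mu|U)\le C\ell^2\log\ell\sum_b\|\nabla_bf\|^2. \tag{A.2}
$$

**Proof of (3.7).** By (A.1) and translation invariance, $\|f^{e_iy}-f\|^2\le C|y|^2D(\eta)$ for $y\ne0$. Since $f^2\le2(f^{e_iy})^2+2(f^{e_iy}-f)^2$,
$$
\mathbb P(\eta(0)\eta(e_i)\ne0)\le2\,\mathbb P(\eta(0)\eta(y)\ne0)+C|y|^2D(\eta).
$$
Now average over the differences $y$ of two distinct sites of a cube of side $m$. $\square$

**Proof of (3.6).** Let $Q$ be the cube and $n_B$ its number of $B$ particles. Set $\omega_x=1\{\eta(x)=-1\}/n_B$, with $\omega_x=0$ if $n_B=0$. Then
$$
m^d\,\mathbb E[a_m;\ b_m>0]=\sum_{x\ne y\in Q}\mathbb E[\omega_x;\ \eta(y)=1].
$$
For each $x$ fix a neighbor $x'\in Q$. The weight $\omega_x$ is invariant under the exchange of $x'$ and $y$. Hence
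$$
\mathbb E[\omega_x;\ \eta(y)=1]\le2\,\mathbb E[\omega_x;\ \eta(x')=1]+2\big\|\omega_x^{1/2}(f^{x'y}-f)\big\|^2 .
$$
The first term is at most $CR$.

For the second term let $\tilde\omega_x$ be the sum of $\omega_z$ over $z\in Q$ with $|z-x|\le1$. The content of $x$ moves by at most one step during the exchanges, so the proof of (A.1) gives
$$
\big\|\omega_x^{1/2}(f^{x'y}-f)\big\|\le2\sum_{b\in\Gamma}\big\|\tilde\omega_x^{1/2}\nabla_bf\big\|
$$
for every self-avoiding path $\Gamma\subset Q$ from $x'$ to $y$.

The effective resistance between any two sites of an $m\times m$ grid is at most $C\log m$ [6]. The same holds in $Q$ for every $d\ge2$, by using planar slices, Rayleigh monotonicity, and the triangle inequality for resistances. The unit current flow from $x'$ to $y$ is acyclic. Decomposing it into paths produces a random $\Gamma$ with $\sum_b\mathbb P(b\in\Gamma)^2\le C\log m$. Averaging over $\Gamma$ and applying Cauchy–Schwarz,
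$$
\big\|\omega_x^{1/2}(f^{x'y}-f)\big\|^2\le C\log m\sum_{b\subset Q}\big\|\tilde\omega_x^{1/2}\nabla_bf\big\|^2 .
$$
Finally, $\sum_x\tilde\omega_x\le2d+1$ and $\sum_{b\subset Q}\|\nabla_bf\|^2\le m^dD(\eta)$. Summing over $x$ and $y$ gives the bound $Cm^{2d}\log m\;\mathcal D$, which proves (3.6). $\square$

## B Appendix: Oblique drift in two dimensions

Sections 2 to 4 use only that all $\nu_i>0$. We show that for $d=2$ the lower bound needs no more than this. The result covers, for example, particles which step only to the right and upwards.

**Proposition B.1.** *For $d=2$, (1.5) holds for all nearest neighbor rates with $\nu_1,\nu_2>0$.*

**Proof.** Set $v_i=p(e_i)-p(-e_i)$ and $\mathbf v=(v_1,v_2)$. We may assume $\mathbf v\neq0$. Write $w_i=w_{0e_i}(\eta_s)$.

*(i) the two nonlinear currents nearly agree.* We claim that for local functions $H_s$ of $\eta_0$ with $|H_s|\le1$,
$$
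\int_{3u/4}^u\big|\mathbb E[(w_2-w_1)H_s]\big|\,ds\le Cu^{-1/4}(\log u)^C. \tag{B.1}
$$
It suffices to prove this on a large torus. The derivation of (3.2) does not use translation invariance, so it applies to the conditional law of $\eta_s$ given $\eta_0$. Let $D^*$ be the Dirichlet form of this law, averaged over $\eta_0$. The conditional entropy lies between $0$ and the unconditional one. With Jensen's inequality we find that $D^*$ satisfies the first bound in (3.1).

The functions $w_1,w_2$ differ by the exchange of $e_1$ and $e_2$. If $f^2$ denotes the conditional law, then
$$
\big|\mathbb E[w_2-w_1\mid\eta_0]\big|\le\|f^{e_1e_2}-f\|\,\big(\|w_1f\|+\|w_2f\|\big).
$$
By (A.1) and Cauchy–Schwarz, the mean of the right side is at most $C(D^*\rho_2)^{1/2}$. Integrating in time and using (3.1), Theorem 4.2, and (4.5) proves (B.1).

*(ii) localization of $X_t$.* Let $L=\sqrt t\log t$ and $1\le K\le t$. Rescale a fixed smooth, compactly supported bump to a function $\Phi$ of length $KL$ along $\mathbf v$ and width $L$, with $0\le\Phi\le1=\Phi(0)$. Set $\phi_s=\Phi(\cdot-\mathbf vs)$. The jump rates of $X_s$ and (2.2) give
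$$
\frac d{ds}\mathbb E\phi_s(X_s)=-\frac1{\rho_0}\sum_{i=1}^2v_i\,\mathbb E[w_iZ_i]+O(L^{-2}),\qquad Z_i=\sum_y\partial_i\phi_s(y)\,\eta_0(-y).
$$
The sum equals
$$
\mathbb E\big[w_1(v_1Z_1+v_2Z_2)\big]+v_2\,\mathbb E\big[(w_2-w_1)Z_2\big].
$$
We have $\|\mathbf v\cdot\nabla\phi_s\|\le CK^{-1/2}$ and $\|\partial_2\phi_s\|\le CK^{1/2}$. By Hoeffding's inequality, outside an event of probability $Ce^{-c\log^2t}$,
$$
|v_1Z_1+v_2Z_2|\le CK^{-1/2}\log t,\qquad|Z_2|\le CK^{1/2}\log t .
$$
For $s\ge t^{1/4}$ we apply (4.5) to the first expectation and (B.1) to the second. For $s\le t^{1/4}$ the derivative is $O(1/L)$, because the jump rates are bounded. Thus
$$
1-\mathbb E\phi_t(X_t)\le o(1)+(\log t)^C\big(K^{-1/2}+K^{1/2}t^{-1/16}\big).
$$
For $K$ a sufficiently high power of $\log t$ the right side tends to $0$. This is (5.1) with $\mathbf vt$ in place of $vte_1$. Step (ii) of Theorem 5.1 then gives the lower bound. $\square$
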